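# Deformed symplectic cohomology is a completion of quantum cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borman, El Alami and Sheridan attach a Maurer–Cartan element to a normal crossings compactification of a Liouville domain. When all divisor weights are at most 2, they show that it deforms symplectic cohomology to quantum cohomology. We compute the deformation for arbitrary weights. It is the relative symplectic cohomology of the skeleton, and it equals the completion of quantum cohomology along the divisor components of weight greater than 2.

## 1. Introduction

### Setting

We use the setting of [BES]. Let $(M^{2n},\omega)$ be closed, with $[\omega]=2\kappa c_1(M)$ and $\kappa>0$. Let $D=D_1\cup\dots\cup D_N$ be an orthogonal simple crossings divisor with each $D_j$ connected. We also write $D_j$ for the Poincaré dual class, and assume
$$2c_1(M)=\sum_j\lambda_jD_j,\qquad \lambda_j\in\mathbb Q_{>0}.$$
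The complement $X=M\setminus D$ has the Liouville form $\theta$ of [BES, §2.3], with Liouville field $Z$ and skeleton $\mathbb L$. Let $\rho^0:M\to[0,1]$ be the continuous function such that the Liouville trajectory of $p$ reaches $D$ at time $-\log\rho^0(p)$. Put $K_\sigma=\{\rho^0\le\sigma\}$, so that $K_0=\mathbb L$.

Grade $R_{\mathbb Z}=\mathbb Z[q_1^{\pm1},\dots,q_N^{\pm1}]$ by $\deg q_j=\lambda_j$. Then $R_{\mathbb Z}=R_0[q^{\pm1}]$, where $R_0$ is the degree zero part and $q$ is a monomial of least positive degree. A *coefficient ring* is a ring $\Lambda=A[q^{\pm1}]$ with $A$ a commutative Noetherian $R_0$-algebra. Examples are the ring $R=\Bbbk[q_1^{\pm1},\dots,q_N^{\pm1}]$ of [BES], the ring $\Bbbk[q^{\pm1}]$ of [BSV], and $\mathbb Z[q^{\pm1}]$. A sphere class $\Gamma$ is counted with weight $\prod_j q_j^{\Gamma\cdot D_j}$.

We write $SH^*_M(K;\Lambda)$ for Varolgunes' relative symplectic cohomology, in the degreewise completed form of [BSV].

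### Previous results

*Hypothesis A* is the condition that $\lambda_j\le2$ for all $j$.

- Over a field $\Bbbk$ of characteristic zero, Borman–El Alami–Sheridan [BES] construct a Maurer–Cartan element $\beta$ for arbitrary weights. Under Hypothesis A they prove $H^*(SC^*(X;\Bbbk)\widehat\otimes R,\ell^1_\beta)\cong QH^*(M;R)$. They conjecture that in general the left side is $SH^*_M(\mathbb L;R)$ [BES, §1.4].
- Pomerleano–Seidel [PS] prove a sharper result when $D$ is smooth and anticanonical.
- Borman–Sheridan–Varolgunes [BSV, Theorem D] show that $K_\sigma$ is $SH$-full when $\lambda_j(1-\sigma)\le2$ for all $j$. Without Hypothesis A, they predict that $SH^*_M(\mathbb L)$ is the common generalized kernel of quantum multiplication by the $D_j$ with $\lambda_j>2$ [BSV, Conjecture 1.20 with Remark 1.21]. They also conjecture that $\mathbb L$ is $SH$-full for the corresponding idempotent [BSV, Conjecture 1.24].
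- For smooth $D$ of weight greater than 2, Jo–Kang [JK] compute the relative symplectic cohomology of circle bundles around $D$ in terms of $QH^*(D)$. They deduce that $QH^*(M)\cong SH^*_M(\mathbb L)$ over $\mathbb Z/k$ when $D$ has degree $k\ge2$. This is the strongest result beyond Hypothesis A that I know of.

### New results

For $0\le\sigma<1$, define the ideal
$$I_\sigma=\big(D_j:\ \lambda_j(1-\sigma)>2\big)\subset QH^*(M;\Lambda).$$
All completions and inverse limits are taken degreewise.

**Theorem A.** *Let $\Bbbk$ be a field of characteristic zero. For arbitrary weights there are isomorphisms of graded $R$-modules*
$$H^*\big(SC^*(X;\Bbbk)\widehat\otimes R,\ \ell^1_\beta\big)\ \cong\ SH^*_M(\mathbb L;R)\ \cong\ \varprojlim_k\, QH^*(M;R)/I_0^k.$$
*The same holds with $R$ replaced by any coefficient ring for which $A$ is a $\Bbbk$-algebra.*

Under Hypothesis A we have $I_0=0$, and this is the main theorem of [BES]. The first isomorphism proves their conjecture. The second is a case of the following result, which has no restriction on the characteristic.

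**Theorem B.** *For every coefficient ring $\Lambda$ and every $\sigma\in[0,1)$, the restriction map $QH^*(M;\Lambda)\to SH^*_M(K_\sigma;\Lambda)$ identifies its target with the $I_\sigma$-adic completion of its source.*

**Corollary C.** *Suppose $A$ is a field. Let $e$ be the idempotent such that $e\,QH^*(M;\Lambda)$ is the common generalized kernel of the generators of $I_\sigma$. Then:*

1. *$SH^*_M(K_\sigma;\Lambda)\cong e\,QH^*(M;\Lambda)$.*
2. *If $e\neq0$, then $K_\sigma$ is $e$-superheavy.*
3. *$e\cdot SH^*_M(K';\Lambda)=0$ for every compact $K'$ disjoint from $K_\sigma$.*

For $\sigma=0$, parts 1 and 3 are the two predictions of [BSV], with field coefficients.

**Examples.** When $A$ is not a field, the completion cannot be replaced by a generalized kernel.

(i) In $\mathbb{CP}^1\times\mathbb{CP}^1$, take the diagonal $D_1$ and two rulings $D_2,D_3$ in general position, with weights $(3,1,1)$. Write $a=D_2$ and $b=D_3$. Then $a^2=q_1q_2$ and $b^2=q_1q_3$, so $QH^*(M;R)=\Bbbk[q_1^{\pm1},a^{\pm1},b^{\pm1}]$. This is a domain, so the generalized kernel of $D_1=a+b$ is zero. But by Theorem A, the deformed cohomology in degree zero is $\Bbbk[(q_1^2/a^3)^{\pm1}][[1+b/a]]$.

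(ii) Let $D\subset\mathbb{CP}^n$ be smooth of degree $d\le n$. Over $\mathbb Z[q^{\pm1}]$, the group $SH^*_M(\mathbb L)$ is the $d$-adic completion of $QH^*(\mathbb{CP}^n)$.

### Method and credit

The main new estimate is Proposition 5.1. If $\lambda_i>2$ and a quantum class is killed by a power of $D_i$, its spectral invariants are uniformly bounded below on Hamiltonians supported in the Liouville cone over a neighbourhood of $D_i$. The other components are handled by an index estimate. A Noetherian induction then produces the completion.

Several ingredients come from earlier work:

- The comparison of action with index is from [BSV], and the shrinking trick is from [TV].
- The relation between divisor classes and simple orbits appears in [GP, PS].
- Gauge transformation by a circle action goes back to [Se]. See [Ri, Ue, GS] for noncompact and local versions.
- Comparing filtered Floer groups by multiplying with a lift of a quantum class is as in [KS].

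Theorem B uses only standard Floer theory on closed monotone manifolds [MS]. Theorem A also uses the construction of $\beta$ in [BES], through the statements listed in §7.

## 2. Floer theory

### Conventions

As in [BES], $\iota_{X_H}\omega=-dH$, and a capped orbit has action $\mathcal A(\gamma,u)=-\int u^*\omega+\int_\gamma H$. A coefficient of degree $d$ has action $\kappa d$. Recapping by $\Gamma$ raises the degree by $2c_1(\Gamma)$ and the action by $2\kappa c_1(\Gamma)$. Thus $\mathcal A-\kappa\deg$ depends only on the orbit.

Inputs are at $s\to+\infty$. Differentials and monotone continuation maps do not decrease action. Almost complex structures are $\omega$-tame. The symbol $o(1)$ denotes a quantity that tends to zero with the size of a perturbation.

Write $QH=QH^*(M;\Lambda)$. The action filtration gives exact sequences
$$\cdots\to HF^j_{>a}(H)\to QH^j\to HF^j_{\le a}(H)\to HF^{j+1}_{>a}(H)\to\cdots.$$
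For continuous $H$, we define these groups as direct limits over nondegenerate $H'<H$. Put
$$c(b,H)=\sup\{a: b\text{ lifts to }HF_{>a}(H)\},$$
so that $c(0,H)=+\infty$. This is monotone and $C^0$-continuous in $H$. For $H=0$,
$$HF^j_{>a}(0)=0\ \text{ if } a\ge\kappa j,\qquad HF^j_{\le a}(0)=0\ \text{ if } a<\kappa(j-2n).\tag{2.1}$$

Let $G,G'$ be autonomous and Poisson commuting. By the pair-of-pants product, an element of $HF_{>a}(G)$ gives maps
$$HF_{>a'}(G')\to HF_{>a+a'}(G+G'),\qquad HF_{\le a'}(G')\to HF_{\le a+a'}(G+G').$$
These products are associative and unital. They are compatible with continuation maps, the exact sequences and the quantum product. In particular,
$$c(bb',G+G')\ge c(b,G)+c(b',G').\tag{2.2}$$

For compact $K$, take direct limits over Hamiltonians that are negative on $K$:
$$V^j_a=\varinjlim HF^j_{>a}(H),\qquad P^j_a=\varinjlim HF^j_{\le a}(H).$$
The complex defining $SH_M(K)$ is the inverse limit of the action quotients of a Floer telescope. These quotients have cohomology $P_a$. Hence there is a Milnor sequence, with $a\to+\infty$:
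$$0\to{\varprojlim}^1P_a^{j-1}\to SH^j_M(K;\Lambda)\to\varprojlim P^j_a\to0.\tag{2.3}$$

### Confinement

**Lemma 2.1.** *Consider a Floer equation on a connected surface with cylindrical ends, with possibly degenerate Hamiltonians on the ends. For each end $e$, let $O_e$ be an open and closed subset of the space of 1-periodic orbits. Let $U\subset M$ be an open set containing these orbits. Fix an end $e_0$. Suppose that every zero-energy solution with limit in $O_{e_0}$ at $e_0$ lies in $U$ and has limit in $O_e$ at each end $e$.*

*Then there is $\hbar>0$ with the following property. For all sufficiently small perturbations of the equation, every solution of energy less than $\hbar$ whose limit at $e_0$ is near $O_{e_0}$ lies in $U$ and has limit near $O_e$ at each end $e$.*

*Proof.* Otherwise there are counterexamples $u_\nu$ whose energies and perturbations tend to zero. No bubbling occurs. So every sequence of translates along an end subconverges to a zero-energy cylinder, that is, to an orbit. Hence on each end the loops $u_\nu(s,\cdot)$ are uniformly close to the set of orbits. By connectedness, they all stay near $O_e$ or all stay near its complement.

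A subsequence of the $u_\nu$ converges on compact sets to a zero-energy solution with limit in $O_{e_0}$. The hypothesis now gives the conclusion for large $\nu$, a contradiction. ∎

### Shrinking

A *neck* is a compact region $\mathcal N=\{\rho_1\le\rho\le\rho_2\}\subset X$, with $\rho>0$ and $Z\rho=\rho$, whose inner boundary bounds a Liouville domain $X_0\subset X$. Extend $\rho$ homogeneously over $X_0\setminus\mathbb L$. A pair $(H,J)$ is *adapted* if $H=L\rho+c$ and $\theta\circ J=d\rho$ on $\mathcal N$, and $H$ has no 1-periodic orbits there. Orbits are then *inner* (in $X_0$) or *outer*. For a capped inner orbit put
$$Q(\gamma,u)=-\int u^*\omega+\int_\gamma\theta=-\sum_j\kappa_j\,u\cdot D_j,\qquad\text{where }\kappa_j=\kappa\lambda_j.$$

The next lemma is the contact Fukaya trick of [TV].

**Lemma 2.2.** *For $\xi\in(0,1]$ there is a diffeomorphism $\Psi$ of $M$, isotopic to the identity, which is the time $\log\xi$ Liouville flow on $X_0$ and the identity outside $X_0\cup\mathcal N$. For adapted $(H,J)$, define*
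$$H^\xi=\xi H\circ\Psi^{-1}\text{ on }\Psi(X_0),\qquad H^\xi=L\rho+\xi c\text{ on }\Psi(\mathcal N),\qquad H^\xi=H-(1-\xi)c\text{ elsewhere}.$$
*Then $\Psi_*J$ is tame, and $\Psi$ identifies the Floer equations of $(H,J)$ and $(H^\xi,\Psi_*J)$, compatibly with PSS isomorphisms. On orbits, the action functional of $H^\xi$ pulls back to*
$$\mathcal A_\xi=\xi\mathcal A+(1-\xi)Q\ \text{ (inner)},\qquad \mathcal A_\xi=\mathcal A-(1-\xi)c\ \text{ (outer)}.\tag{2.4}$$

*Proof.* Let $f$ equal $\xi$ near $X_0$, equal $1$ beyond the neck, and be a nondecreasing function of $\rho$ on the neck. Let $\Psi(p)$ be the time $\log f(p)$ Liouville flow of $p$. Then $\Psi^*\theta=f\theta$. On the neck, $\Psi^*\omega=f\omega+f'\,d\rho\wedge\theta$. This form tames $J$, because $(d\rho\wedge\theta)(w,Jw)=d\rho(w)^2+\theta(w)^2$.

Since $X_\rho$ commutes with $Z$ and preserves $f$, we have $\Psi_*X_H=X_{H^\xi}$. The same holds for continuation and PSS data that have the adapted form on the neck. Stokes' theorem gives (2.4). ∎

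## 3. Radial Hamiltonians

We recall the geometry from [BES, §§2.3–2.4]. There are Liouville invariant open sets $U_j\supset D_j$ covering $M\setminus\mathbb L$, and Poisson commuting functions $r_j:U_j\to[0,\kappa_j)$ with $Zr_j=r_j-\kappa_j$. The function $r_j$ vanishes exactly on $D_j$ and generates a circle action rotating once around $D_j$. Put
$$y_j=\kappa_j-r_j,\qquad z_j=y_j/\kappa_j,\qquad \sigma_j=1-2/\lambda_j.$$
Extend $y_j$ and $z_j$ by zero outside $U_j$. Then $Zz_j=z_j$ and $\rho^0=\max_jz_j$. The circle actions commute with $Z$.

Fix a small $\delta_0>0$, so that for each index set $\mathcal J$ the set $\{r_j\le3\delta_0\kappa_j\text{ for } j\in\mathcal J\}$ is compact and lies in an equivariant tubular neighbourhood of $D_{\mathcal J}=\bigcap_{j\in\mathcal J}D_j$. The cone
$$\mathsf C_j=\{p\in U_j: z_j\ge(1-\delta_0)\rho^0\}$$
is closed near $D$ and Liouville invariant. So it is closed in $M\setminus\mathbb L$.

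A Hamiltonian is *radial* if it has the form $G=g(z_1,\dots,z_N)$, where $g$ is smooth, constant near $0$, and satisfies $\partial_jg=0$ wherever $z_j<(1-\delta_0)\max_lz_l$. Since the cones are closed, radial Hamiltonians are smooth on $M$. They Poisson commute with one another, and
$$X_G=\sum_jv_jX_{y_j},\qquad v_j=\kappa_j^{-1}\partial_jg.$$
In particular, $X_G$ is tangent to each $D_j$. Define
$$\mu_G=g+\sum_j(\sigma_j-z_j)\,\partial_jg.$$

**Lemma 3.1.** *Let $\gamma$ be a 1-periodic orbit of a radial $G$, through a point $p$. Then $v_j\in\mathbb Z$ unless $p\in D_j$. The orbit has a canonical cap, with action*
$$g+\sum_j(1-z_j)\,\partial_jg.\tag{3.1}$$
*For a small nondegenerate perturbation of $G$, capped orbits near this one satisfy*
$$2\sum_jv_j-o(1)\le\deg\le2\sum_jv_j+2n+o(1).\tag{3.2}$$
*Consequently, every generator on an orbit near $\gamma$ satisfies*
$$\mathcal A-\kappa\deg\ \ge\ \mu_G(p)-2n\kappa-o(1).\tag{3.3}$$

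*Proof.* Let $\mathcal J=\{j:p\in\mathsf C_j\}$. The orbit is $t\mapsto\exp(tv)\cdot p$, for the torus action generated by the $y_j$ with $j\in\mathcal J$. Move $p$ by the Liouville flow into the tubular neighbourhood of $D_{\mathcal J}$, and then radially to $D_{\mathcal J}$. Both motions are equivariant, which gives the integrality statement. The loops $\exp(tv)\cdot p'$ along this path sweep out a cap of area $-\sum v_jr_j(p)$. This gives (3.1).

Normalize the mean index $\Delta$ so that nondegenerate orbits satisfy $\Delta\le\deg\le\Delta+2n$ [SZ]. It is continuous, and it is constant under deformations that preserve the spectrum of the return map. The linearized flow of $G$ differs from that of $\exp(tv)$ by the shear $1+tB$, where $B=\sum X_{y_j}\otimes dv_j$. Here $B^2=0$, and $B$ commutes with the differential of $\exp(v)$. So scaling $B$ to zero preserves the spectrum. Moving $p$ along the path above also preserves it.

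At the end of the path, the flow rotates the normal lines by the angles $-2\pi v_jt$. Hence $\Delta=2\sum v_j$, which proves (3.2). Subtracting $2\kappa\sum v_j$ from (3.1) gives $\mu_G$, and (3.3) follows. ∎

We also need a smooth maximum. For small $\eta>0$ and nonzero $t=(t_l)$ with $t_l\ge0$, let
$$m(t)=\mathbb E\max_l(Y_lt_l).$$
Here the $Y_l$ are independent random variables of mean 1, with smooth densities supported in $[1-\eta/2,1+\eta/2]$. Then $\partial_lm$ is the expectation of $Y_l$ on the event that the maximum is attained at $l$. The following properties are immediate:

- $m$ is smooth and homogeneous of degree one, and $\max t\le m\le(1+\eta)\max t$.
- $0\le\partial_lm\le1$ and $\sum_l\partial_lm\le1+\eta$.
- $\partial_lm=0$ where $t_l<(1-\eta)\max t$.
- The conditions $m=t_l$, $\partial_lm=1$, and "$\partial_{l'}m=0$ for all $l'\ne l$" are equivalent.

We set $m(0)=0$, and $m=0$ for an empty list of arguments.

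## 4. A divisor class is a single Floer generator

In §§4–5, fix $i$ with $\lambda_i>2$, that is, $\kappa_i>2\kappa$. Choose $\delta\in(0,\delta_0/2)$ with
$$\delta\kappa_i<\kappa,\qquad(1-2\delta)\kappa_i>2\kappa.$$

### An energy threshold

Fix a tame $J_0$ preserving every $TD_j$. Fix a function $H_0$ of $r_i$, positive on $D_i$ and supported in $\{r_i<\delta\kappa_i/2\}$, with $0\le H_0\le\delta\kappa_i/4$.

View the plane as $(\mathbb R\times S^1)\cup\{o\}$, with $o$ at $s=+\infty$. On the disc $\{s\ge0\}\cup\{o\}$, use $J_0$ and a Hamiltonian $H_s=\zeta(s)H_0$. Here $\zeta$ decreases from $1$ near $s=0$ to $0$ for $s\ge1$. For a solution of a continuation equation write
$$\mathcal E(u)=\int|\partial_su|^2+\int(-\partial_sH_s)(u).$$
For a monotone homotopy, both terms are nonnegative.

There is $\hbar_0>0$ such that *every solution on this disc with $u(o)\in D_i$ has $\mathcal E(u)>\hbar_0$, even after a sufficiently small perturbation of the equation.* Otherwise, a sequence of solutions would have energy tending to zero. It would subconverge in the interior to a constant in $D_i$. The second term of $\mathcal E$ would then tend to $H_0|_{D_i}>0$, a contradiction.

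### The Hamiltonians $\chi_\epsilon$

Choose the parameter $\eta$ of the smooth maximum with $4\eta<\delta$ and $5\eta\kappa_i<\hbar_0$. Put $\epsilon_0=(1-\delta)(1-4\eta)$. For $0<\epsilon\le\epsilon_0$, define the radial Hamiltonian
$$\chi_\epsilon=\kappa_i\,m(t_0,\dots,t_N),\qquad t_0=\epsilon,\quad t_i=z_i,\quad t_j=(1-\delta)z_j\ \ (j\ne 0,i).$$
It is positive, and it attains its maximum $\kappa_i$ exactly on $D_i$. By Euler's identity, $\mu_{\chi_\epsilon}$ is bounded independently of $\epsilon$.

Let
$$\Sigma_\epsilon=\{\chi_\epsilon=y_i\},\qquad W_i=\{z_i>(1-\delta/2)\rho^0\}.$$
The set $\Sigma_\epsilon$ is a compact neighbourhood of $D_i$. Every compact subset of the open set $W_i$ lies in the interior of $\Sigma_\epsilon$ for small $\epsilon$.

Let $U\supset\Sigma_\epsilon$ be a sufficiently small open sublevel set of $\chi_\epsilon-y_i$. Its closure is a compact subset of $\mathsf C_i$, invariant under the $i$th circle action. On $\overline U\setminus\Sigma_\epsilon$ we have $0<v_i<1$. So by Lemma 3.1, the 1-periodic points of $\chi_\epsilon$ in $\overline U$ are exactly the points of $\Sigma_\epsilon$.

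**Proposition 4.1.** *For each $\epsilon\in(0,\epsilon_0]$ there is a tame $J$, and there are regular pairs $(\chi',J')$ arbitrarily $C^\infty$-close to $(\chi_\epsilon,J)$, with the following properties.*

*(a) The orbits of $\chi'$ meeting $\overline U$ are the critical points of a Morse function on $D_i$ with a unique local minimum. With the constant cap, a critical point of index $l$ has degree $l+2$ and action $\kappa_i+o(1)$.*

*(b) The generator $x$ at the minimum is a cocycle, and $D_i=c\,[x]$ for a unit $c\in R_0$.*

*In particular, $c(D_i,\chi_\epsilon)\ge\kappa_i$ for every coefficient ring.*

*Proof.* It suffices to work over $R_{\mathbb Z}$.

**Step 1: reduction to $\epsilon=\epsilon_0$.** Write $\chi=\chi_{\epsilon_0}$, with minimum $\chi_{\min}=\kappa_i\epsilon_0$. Our choices give
$$\chi_{\min}>2\kappa,\qquad\kappa_i-\chi_{\min}<2\kappa.\tag{4.1}$$
On $D$ we have $\chi\ge(1-\delta)\kappa_i$. Where $\chi\ge(1-\eta)(1-\delta)\kappa_i$, we have $\partial_0m=0$ and hence $Z\chi=\chi$. So
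$$\mathcal N=\Big\{1-\eta\le\frac{\chi}{(1-\delta)\kappa_i}\le1-\frac\eta2\Big\}$$
is a neck, with $\rho=\chi$. Choose $J$ equal to $J_0$ near $D$, with $\theta\circ J=d\chi$ on $\mathcal N$.

The Reeb period spectrum has measure zero. So we can choose $\tau<1$ arbitrarily close to $1$ such that $\tau\chi$ has no 1-periodic orbits in $\mathcal N$, and $\tau\chi_{\min}>2\kappa$. Near $D_i$ we have $\tau\chi=\tau y_i$. Thus $D_i$ is a Morse–Bott family of constant orbits with normal index 2.

Let $(\chi',J')$ be a sufficiently small regular perturbation of $(\tau\chi,J)$, supported off the neck. Near $D_i$, perturb by an invariant extension of a Morse function on $D_i$ with one local minimum.

By homogeneity of $m$, we have $(\tau\chi_{\epsilon_0})^\xi=\tau\chi_{\xi\epsilon_0}$. Lemma 2.2 therefore transports these data to any $\epsilon$. Property (a) holds because $\tau\chi_\epsilon$ has $0<v_i<1$ on all of $\overline U$. Property (b) is preserved by the transport, so it remains to prove (b) for $\epsilon_0$.

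**Step 2: possible outputs of the PSS map.** We have $H_0\le\tau(\chi-\chi_{\min})$. Extend the equation from the disc to the plane by interpolating monotonically, through convex combinations, from $H_0$ to $\tau(\chi-\chi_{\min})$. Interpolate from $J_0$ to $J$ without changing it near $D$. All vector fields and almost complex structures involved preserve every $D_j$. By Gromov's graph construction, a solution not contained in $D_j$ meets it positively.

After a small generic perturbation, rigid solutions with $u(o)\in D_i$ define a cocycle in $CF^2(\chi')$ representing $D_i$. The output of such a solution has action
$$\mathcal A=\tau\chi_{\min}+\mathcal E(u)\ \ge\ \tau\chi_{\min}+\hbar_0-o(1).\tag{4.2}$$

We claim that for small perturbations every output is $x$, recapped by a class with $c_1=0$. Suppose not, and take counterexamples $u_\nu$ with perturbations tending to zero. Pass to a subsequence. The outputs converge to an orbit $\gamma$ of $\tau\chi$, and carry its canonical cap recapped by classes of a fixed Chern number $k$. Since $0\le v_i\le\tau<1$, either $\gamma\subset D_i$ or $v_i=0$.

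Suppose $\gamma\subset D_i$. Its canonical action is $\tau\kappa_i$, so (4.1) and (4.2) give $k\ge0$. The degree is $2=l+2+2k$. Hence $l=k=0$, and these were not counterexamples.

So $v_i=0$. By (3.1) and Euler's identity, the canonical action is
$$\tau\kappa_i\Big(\epsilon_0\,\partial_0m+(1-\delta)\sum_{j\ne0,i}\partial_jm\Big)\le\tau\kappa_i(1-\delta)(1+\eta)<\tau\chi_{\min}+\hbar_0.$$
Thus (4.2) forces $k\ge1$. But (3.2) gives $2\ge2\sum v_j+2k$, and all $v_j\ge0$. Hence $k=1$ and $v=0$. So $\gamma$ is a constant orbit in $\{\chi=\chi_{\min}\}\subset X$, and
$$\mathcal E(u_\nu)\to2\kappa,\qquad\mathcal A_\xi(\text{output})\to2\kappa+\xi\tau\chi_{\min}\quad\text{for each }\xi\in(0,1].\tag{4.3}$$

**Step 3: excluding the remaining output.** A subsequence of the $u_\nu$ converges on compact sets, modulo bubbling, to a solution $u$ of the unperturbed equation on the plane.

Suppose there is a bubble. Every bubble has area at least $2\kappa$. By (4.3), there is exactly one, its class $\Gamma$ has area $2\kappa$, and $\mathcal E(u)=0$. Then $u$ is constant at a point where $\chi=\chi_{\min}$, so $u(o)\notin D$. Since $u_\nu(o)\in D_i$, the bubble is attached at $o$, passes through $u(o)$, and meets $D_i$. Positivity of intersections gives
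$$2\kappa=\sum_j\kappa_j\,\Gamma\cdot D_j\ge\kappa_i,$$
a contradiction.

So there is no bubble, and $u(o)\in D_i$. Along some sequence $s\to-\infty$, the loops $u(s,\cdot)$ converge to an orbit $\gamma'$. Cap it by $u$ with the reversed orientation. By Lemma 2.2, $\mathcal A_\xi$ is monotone along the cylindrical end of each $u_\nu$. Hence
$$\mathcal A_\xi(\gamma')\le2\kappa+\xi\tau\chi_{\min}\qquad\text{for all }\xi\in(0,1].\tag{4.4}$$
If $\gamma'$ is outer, then $\mathcal A_\xi(\gamma')=\tau\chi_{\min}+\mathcal E(u)>2\kappa$, independently of $\xi$. If $\gamma'$ is inner, then as $\xi\to0$,
$$\mathcal A_\xi(\gamma')\to\sum_j\kappa_j\,u\cdot D_j\ge\kappa_i>2\kappa.$$
Both cases contradict (4.4). This proves the claim.

**Step 4: the coefficient is a unit.** We have shown that $D_i$ is represented by $cx$ for some $c\in R_0$. The class $D_i$ is not torsion, since the divisor has positive symplectic volume. So $c\ne0$. As $R_{\mathbb Z}$ is a domain, $x$ is a cocycle.

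Compute the inverse PSS image of $x$ with a monotone homotopy from $\chi'$ to the constant $\max\chi'$. We have $\mathcal A(x)=\max\chi'-o(1)$. So the planes contributing to the component in $H^2(M;\mathbb Z)\otimes R_0$ have $\mathcal E=o(1)$. By the compactness argument that defined $\hbar_0$, their centres lie near the maximum set $D_i$ of $\chi$.

This component of $[x]$ is therefore supported in a tubular neighbourhood of $D_i$. So it equals $c'D_i$ for some $c'\in R_0$. Then $cc'D_i=D_i$, and hence $cc'=1$. ∎

## 5. The spectral estimate

**Proposition 5.1.** *There is a constant $C$ with the following property. For every coefficient ring, every Hamiltonian $F$ compactly supported in $W_i$, and every $b\in QH^j$ with $D_i^kb=0$,*
$$c(b,F)\ge\kappa j-C-k\kappa_i.$$

*Proof.* **Step 1: reductions.** There is a radial function $\phi\ge0$, compactly supported in $W_i$ and positive on $\operatorname{supp}F$. For example, take a product of cutoff functions of $z_i$ and of the ratios $z_l/z_i$, the latter equal to $1$ on $[0,1]$.

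Let $e>0$ be a small regular value of $\phi$. By monotonicity, we may replace $F$ by $-g(\phi)$, where $g=0$ on $(-\infty,e]$, $g'>0$ on $(e,\infty)$, and $g$ is large. Near $\{\phi=e\}$ this Hamiltonian generates an arbitrarily slow reparametrization of a nonsingular flow. Hence
$$O=\{p: F(p)<0,\ p\text{ is 1-periodic for }F\}$$
is open and closed in the set of 1-periodic points.

Choose $\epsilon$ with $\operatorname{supp}F\subset\operatorname{int}\Sigma_\epsilon$, and write $\chi=\chi_\epsilon$ and $\Sigma=\Sigma_\epsilon$. We will prove, with $C$ independent of $F$ and $\epsilon$, that for every $j$ and every $b\in QH^j$,
$$c(b,F)<\kappa j-C\quad\Longrightarrow\quad c(D_ib,F+\chi)\le c(b,F)+\kappa_i.\tag{5.1}$$
Since $\chi\ge0$, this gives
$$c(b,F)\ge\min\{\kappa j-C,\ c(D_ib,F)-\kappa_i\}.$$
The proposition then follows by induction on $k$.

**Step 2: two product equations.** Choose a radial Hamiltonian $\bar\chi\ge0$ that equals $\chi-y_i$ near $\overline U$. To do so, compose $\chi-y_i$ with a function that is the identity for small values and then becomes constant. We have $\bar\chi=0$ on $\Sigma$.

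The time-one maps of $F$, $F+\chi$ and $F+\bar\chi$ agree on $\operatorname{int}\Sigma$. So $O$ is open and closed in each of their fixed point sets. Likewise, $\Sigma$ is open and closed in the fixed point sets for $\chi$ and $\bar\chi$.

On the pair of pants, choose circle-valued functions $\vartheta_1,\vartheta_2$. Each $\vartheta_l$ equals $t$ on the output end and on the $l$th input end, and equals $0$ on the other input end. Consider the flat Hamiltonian terms
$$F\,d\vartheta_1+\chi\,d\vartheta_2\qquad\text{and}\qquad F\,d\vartheta_1+\bar\chi\,d\vartheta_2.$$
Let $\varphi^t$ be the circle action of $y_i$. For maps into $U$, the gauge transformation
$$u\mapsto\bar u=\varphi^{-\vartheta_2}(u)$$
turns the first equation into the second, if we transform the almost complex structures accordingly. On the $\chi$-end we use the structure $J$ of Proposition 4.1.

The inclusion $U\subset U_i$ is equivariantly homotopic to a map into $D_i$. Indeed, one flows along $Z$, cut off by a function of $r_i$, into a tubular neighbourhood, and then contracts the fibres. This homotopy takes $u$ and $\bar u$ to the same map. It therefore matches caps, compatibly with all solutions in $U$.

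On the two ends where it is nontrivial, the gauge transformation lowers degree by $2$ and action by $\kappa_i$. These shifts are locally constant on the space of loops, so they can be read off on loops in $D_i$. The transformation also conjugates the linearized operators. As in the construction of the Seidel map [Se, Ri], it identifies orientation lines and preserves signed counts.

**Step 3: perturbations.** Take $\chi'$ and $x$ from Proposition 4.1. Choose small perturbations $F',G',\bar\chi',\bar G'$ of $F,\ F+\chi,\ \bar\chi,\ F+\bar\chi$, and of the remaining data, subject to two conditions:

- The data for the two products correspond over $\overline U$ under the gauge transformation.
- On a fixed neighbourhood $U'$ of $\operatorname{supp}F$ with closure in $\operatorname{int}\Sigma$, the Floer data for $\bar G'$ equal those for $F'$.

These conditions are compatible with regularity. A solution that stays in the closed region where its data are prescribed is regular by correspondence. All other solutions are made regular by perturbing outside that region.

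We obtain three chain maps:

- $\mathsf m:CF(F')\to CF(G')$, the product with $x$.
- $\bar{\mathsf m}:CF(F')\to CF(\bar G')$, the product with the PSS cocycle of $1$ in $CF(\bar\chi')$. All terms of this cocycle have action at least $-o(1)$, because $\bar\chi\ge0$.
- $\mathsf c:CF(F')\to CF(\bar G')$, a continuation map whose data are monotone up to $o(1)$ and independent of $s$ over $U'$.

From now on, shift degrees in $CF(G')$ down by $2$ and actions down by $\kappa_i$. All three maps then preserve degree and lower action by at most $o(1)$.

The usual gluing homotopy between $\bar{\mathsf m}$ and $\mathsf c$ also lowers action by at most $o(1)$. Indeed, it uses small perturbations of terms $F\alpha+\bar\chi\alpha'$ with $d\alpha=0$ and $d\alpha'\le0$.

**Step 4: short action windows.** A zero-energy solution of any of the unperturbed Floer, continuation or product equations that starts in $O$ stays in $O\subset\Sigma$. So Lemma 2.1 applies. We use the orbit set $\Sigma$ on the $\chi$- and $\bar\chi$-ends, and $O$ on the other ends. We use the open set $U$ for the products, and $U'$ for the continuation equation and for the Floer equations of $F$, $F+\chi$ and $F+\bar\chi$. Let $\hbar$ be a common constant.

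Consider an action window of length less than $\hbar/2$ whose endpoints avoid the (shifted) action spectra of $F$, $F+\chi$ and $F+\bar\chi$. For small perturbations, the three maps and the homotopy act on the subquotient complexes of this window. By Lemma 2.1, the generators near $O$ span a direct summand of each such complex. The three maps preserve these summands. Denote their restrictions by the subscript $O$.

The solutions counted by $\mathsf c_O$ lie in $U'$. They are Floer trajectories of index zero, so $\mathsf c_O$ is the identity. Hence $\bar{\mathsf m}_O$ is a quasi-isomorphism.

The solutions counted by $\bar{\mathsf m}_O$ lie in $U$, and their second input is near $\Sigma$. That input has degree $0$ and action at least $-o(1)$. By Proposition 4.1(a), it must be the gauge transform of $x$, with a coefficient of degree zero. The solutions counted by $\mathsf m_O$ also lie in $U$. Therefore, under the gauge identification,
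$$\bar{\mathsf m}_O=c_0\,\mathsf m_O\qquad\text{for some }c_0\in A.$$
Since $c_0\mathsf m_O=\mathsf m_Oc_0$ is bijective on cohomology, $\mathsf m_O$ is both injective and surjective on cohomology.

**Step 5: conclusion.** An orbit of $F$ or $F+\chi$ outside $O$ lies in $\{F=0\}$. There $\mu_F=0$ and $\mu_{F+\chi}=\mu_\chi$. By (3.3), the generators not near $O$ satisfy $\mathcal A\ge\kappa\deg-C_0$, with $C_0$ independent of $F$ and $\epsilon$. Put $C=C_0+4\kappa$.

Let $a<\kappa j-C$ lie outside the spectra. In degrees at least $j-3$, every generator of action at most $a$ is near $O$. In these degrees the actions are also bounded below, by (3.3), uniformly over small perturbations. The spectra are closed and nowhere dense. So we can cover the relevant action range by finitely many windows as in Step 4, and then choose the perturbations.

The long exact sequences of the mapping cones now show that $\mathsf m$ is injective on $HF^j_{\le a}(F')$. By Proposition 4.1(b), $\mathsf m$ induces on $QH$ the product with a unit multiple of $D_i$. So if $b$ does not lift above level $a$ for $F'$, then $D_ib$ does not lift above the unshifted level $a+\kappa_i$ for $G'$.

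Let the perturbations tend to zero, and then let $a$ decrease to $c(b,F)$. This proves (5.1). ∎

## 6. Proof of Theorem B

Fix $\sigma$, and let $S=\{i:\sigma_i>\sigma\}$. Then $I_\sigma=(D_i:i\in S)$, and $\lambda_i>2$ for $i\in S$. The groups $V_a$ and $P_a$ now refer to $K_\sigma$.

Let $B$ be the subalgebra of $QH^0$ spanned by even-dimensional cohomology classes with coefficients. It is a commutative finite $A$-algebra. For $i\in S$, choose $d_i=D_i^{k_i}q^{-l_i}\in B$ with $k_i>0$. Let $\mathfrak i\subset B$ be the ideal generated by the $d_i$. On each $QH^j$, the $\mathfrak i$-adic and $I_\sigma$-adic filtrations are cofinal.

### Separating the two kinds of components

Put $w_j=\max(z_j-\sigma,0)$. Using a smooth maximum with $\eta<\delta_0/3$, let
$$m_+=m(w_j:j\in S),\qquad m_-=m(w_j:j\notin S).$$
Choose a smooth nondecreasing function $\zeta$ on $[0,\infty]$ that vanishes exactly on $[0,1-\eta]$ and equals $1$ on $[1,\infty]$. Define
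$$\psi_\pm=m_\pm\,\zeta(m_\pm/m_\mp),$$
with $\psi_\pm=0$ at $w=0$. Choose a smooth convex function $h$ with $h=0$ near $0$ and $h(t)=t-1$ for large $t$. Put
$$G_\nu^\pm=h(\nu\psi_\pm),\qquad G_\nu=G^+_\nu+G^-_\nu.$$

The functions $\psi_\pm$ are smooth where $w\neq0$. They depend on $w_j$ only where $w_j\ge(1-3\eta)\max w$. So $G^\pm_\nu$ is radial. The $G_\nu$ increase with $\nu$, vanish near $K_\sigma$, and tend to $+\infty$ off $K_\sigma$. Therefore
$$V_a=\varinjlim_\nu HF_{>a}(G_\nu),\qquad P_a=\varinjlim_\nu HF_{\le a}(G_\nu).$$
In particular, the products of §2 pass to these limits.

Since $\psi_\pm$ is homogeneous in $w$, Euler's identity gives, with $t=\nu\psi_\pm$,
$$\mu_{G^\pm_\nu}=h(t)-th'(t)+\nu h'(t)\sum_j(\sigma_j-\sigma)\,\partial_j\psi_\pm.$$
Here $-1\le h-th'\le0$. The function $\psi_+$ is nondecreasing in $w_j$ for $j\in S$ and nonincreasing in $w_j$ for $j\notin S$. The opposite holds for $\psi_-$. Hence
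$$\mu_{G^+_\nu}\ge-1,\qquad\mu_{-G^-_\nu}\ge0.$$
By (3.3), for all $\nu$,
$$HF^j_{\le a}(G^+_\nu)=0\quad\text{if }a<\kappa(j-2n)-1,\tag{6.1}$$
$$c(b,-G^-_\nu)\ge-2n\kappa\quad\text{for all }b\in B.\tag{6.2}$$

**Lemma 6.1.**

*(a) There is $a_0>0$ such that each $d_i$ lifts to $V^0_{a_0}$.*

*(b) There is $C$ such that $P^j_{a+C}\to P^j_a$ is zero whenever $a<\kappa(j-2n)-1$.*

*(c) Let $b\in B$ be killed by a power of $\mathfrak i$. There is $C_b$ such that $c(b^N,G)>-C_b$ for every $G$ vanishing near $K_\sigma$.*

*Proof.* (a) On $K_\sigma$ we have $\chi_\epsilon\le\kappa_i\max(\sigma,2\epsilon)$. By Proposition 4.1, $D_i$ lifts to $V^2_a$ for every $a<\kappa_i(1-\sigma)$. For $i\in S$, this bound exceeds $2\kappa$. Taking powers and multiplying by $q^{-l_i}$, which has action $-2\kappa k_i$, gives the claim.

(b) Take $C>2n\kappa$. By (6.2), the unit lifts to $HF_{>-C}(-G^-_\nu)$. Multiplying by this lift factors the transition map as
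$$HF^j_{\le a+C}(G_\nu)\to HF^j_{\le a}(G^+_\nu)\to HF^j_{\le a}(G_\nu).$$
The middle group vanishes by (6.1).

(c) At a point outside $K_\sigma$ where $\psi_-=0$, we have $m_-\le(1-\eta)m_+$. So $\rho^0=z_i$ there for some $i\in S$. Thus the open sets $\{\psi_->0\}$ and $W_i$, for $i\in S$, cover $M\setminus K_\sigma$. It follows that
$$G\ge-G^-_\nu+\sum_{i\in S}F_i$$
for some $\nu$ and some radial $F_i$ compactly supported in $W_i$. By (2.2),
$$c(b^N,G)\ge c(b^{N-|S|},-G^-_\nu)+\sum_{i\in S}c(b,F_i).$$
Now apply (6.2) and Proposition 5.1. ∎

### Towers

We regard the towers $V^j=\{V^j_a\}$ and $P^j=\{P^j_a\}$, as $a\to+\infty$, as objects of the abelian category of pro-modules. There is an exact sequence
$$V^j\to QH^j\to P^j\to V^{j+1}.\tag{6.3}$$
An element of $B$ acts on these towers by multiplication with any lift to some $V^0_a$. Two lifts agree at a sufficiently low level, so this is a well-defined action of $B$ on (6.3).

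Call an endomorphism $d$ of a tower $Y$ *topologically nilpotent* if each projection $\pi_a:Y\to Y_a$ satisfies $\pi_ad^k=0$ for large $k$. This property passes to subobjects and quotients, as one sees by representing them levelwise. If such a $d$ is an epimorphism, then every $\pi_a$ vanishes, so $Y=0$.

**Lemma 6.2.** *Every $d\in\mathfrak i$ is topologically nilpotent on $P^j$. If $b\in B$ is killed by a power of $\mathfrak i$, then $b^N$ acts by zero on $V^j$.*

*Proof.* By Lemma 6.1(a) and (2.1), $d^k$ lifts to level $ka_0-C$, with $C$ independent of $k$. So $\pi_ad^k$ factors through the projection $P^j\to P^j_{a-ka_0+C}$. By Lemma 6.1(b), this projection is zero for large $k$.

By Lemma 6.1(c), $b^N$ lifts to $HF_{>-C_b}(-G_\nu)$ for every $\nu$. Multiplication by $b^N$ therefore factors as
$$HF^j_{>a+C_b}(G_\nu)\to HF^j_{>a}(0)\to HF^j_{>a}(G_\nu).$$
The middle group vanishes for $a\ge\kappa j$. ∎

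### Noetherian induction

For a finitely generated $A$-module $E$, let $QH^j(E)$ and $P^j(E)$ be defined with coefficients $E[q^{\pm1}]$. Put
$$\widehat{QH}{}^j(E)=\{QH^j(E)/\mathfrak i^kQH^j(E)\}_k.$$
By Lemma 6.1(a) and (2.1), $\mathfrak i^kQH^j(E)$ maps to zero in $P^j_a(E)$ once $k$ is large. So there is a morphism of towers
$$\phi_E:\widehat{QH}{}^*(E)\to P^*(E).$$
We claim that $\phi_E$ is an isomorphism in every degree, for every $E$.

A short exact sequence of modules gives compatible long exact sequences on both sides. On the left this uses the Artin–Rees lemma, which applies because $QH^j(E)$ is finitely generated. By the five lemma and prime filtrations, it suffices to treat $E=A/\mathfrak p$ with $\mathfrak p$ prime. By Noetherian induction, we may assume the claim for all strictly larger primes. Replace $A$ by $A/\mathfrak p$. Then $A$ is a domain, and $\phi_{A/f}$ is an isomorphism for every $f\ne0$.

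Over the fraction field of $A$, the algebra $B$ becomes Artinian. There, $1$ is the sum of an element killed by a power of $\mathfrak i$ and an element of the ideal generated by $\mathfrak i$. Clearing denominators and torsion gives
$$0\ne f=b+d,\qquad f\in A,\quad b\in B,\quad \mathfrak i^kb=0,\quad d\in\mathfrak i.$$

Write $\phi=\phi_A$. By (6.3), $\ker\phi^j$ is a quotient of $V^j$, and $\operatorname{coker}\phi^j$ is a subobject of $V^{j+1}$. By Lemma 6.2, $b$ is nilpotent on both. The element $d$ is topologically nilpotent on both, since it is so on $\widehat{QH}{}^j$ and on $P^j$. Hence $f$ is topologically nilpotent on both.

Now use the long exact sequences of $0\to A\xrightarrow{f}A\to A/f\to0$. Write $r$ for reduction and $\partial$ for the connecting maps. The following diagram chases are valid in any abelian category.

*The kernel vanishes.* Let $\phi x=0$. Since $\phi_{A/f}$ is injective, $rx=0$, so $x=fy$. Then $f\phi y=0$. Since $\phi_{A/f}$ is surjective, $\phi y=\phi\,\partial w$ for some $w$. So $x=f(y-\partial w)$ with $y-\partial w\in\ker\phi$. Thus $f$ is an epimorphism on $\ker\phi$, and $\ker\phi=0$ in all degrees.

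*The cokernel vanishes.* Given $p\in P^j$, write $rp=\phi_{A/f}\,w$. Then $\phi\,\partial w=0$, so $\partial w=0$ and $w=rx$. Hence $p-\phi x$ is divisible by $f$. Thus $f$ is an epimorphism on $\operatorname{coker}\phi$, and $\operatorname{coker}\phi=0$.

This proves the claim. The tower $\widehat{QH}{}^j$ has surjective transition maps, and both $\varprojlim$ and $\varprojlim^1$ depend only on the pro-object. So for every coefficient ring,
$${\varprojlim}^1P^j_a=0,\qquad\varprojlim P^j_a=\varprojlim_k\,(QH/I_\sigma^k)^j.\tag{6.4}$$
Together with (2.3), this proves Theorem B. ∎

### Proof of Corollary C

If $A$ is a field, then $\mathfrak i^k=(1-e)B$ for large $k$. Part 1 follows from Theorem B.

Apply Lemma 6.1(c) to $b=e$. By monotonicity,
$$c(e,H)\ge\min_{K_\sigma}H-C_e$$
for every autonomous $H$. Replacing $H$ by $\nu H$, dividing by $\nu$ and letting $\nu\to\infty$ gives superheaviness [EP], in our sign convention. This is part 2.

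For part 3, choose autonomous Hamiltonians $H_\nu$, cofinal for $K'$, with $H_\nu=\nu$ near $K_\sigma$. Then $e$ lifts to $HF_{>-C_e}(\pm(H_\nu-\nu))$. So multiplication by $e=e^2$ factors as
$$HF^j_{\le a+2C_e}(H_\nu)\to HF^j_{\le a+C_e}(\nu)\to HF^j_{\le a}(H_\nu).$$
By (2.1), the middle group vanishes for large $\nu$. Thus $e$ acts by zero on both outer terms of (2.3) for $K'$. Being idempotent, it acts by zero on the middle term. ∎

## 7. Proof of Theorem A

Now $\sigma=0$ and $A$ is a $\Bbbk$-algebra. Write $SC_\Lambda=SC^*(X;\Bbbk)\otimes\Lambda$. Its completion $SC^*(X;\Bbbk)\widehat\otimes\Lambda$ is taken with respect to the degree of the coefficients.

### What we use from [BES]

The following statements hold for arbitrary weights. Hypothesis A enters [BES] only in §4.6, to remove the completion.

**(B1)** [BES, §§2.5, 3.3, 3.4] There are a neck $\mathcal N$, defined by a homogeneous smoothing $\rho$ of $\rho^0$, and adapted pairs $(H_\nu,J_\nu)$. On and outside the neck,
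$$H_\nu=\nu L(\rho-\rho_*)+k_\nu,\qquad L>0,\quad 0<\rho_*<\min_{\mathcal N}\rho,\quad k_1\le k_2\le\dots\le0,$$
with $k_\nu=0$ on $\mathcal N$. The continuation data are monotone and have the adapted form on $\mathcal N$. All Floer and continuation solutions in $M$ with inner output are regular.

For a certain constant $C_*>0$, define on generators of $CF(H_\nu)$
$$\mathcal F=C_*\nu+\kappa^{-1}\mathcal A,\qquad\mathscr P=\mathcal F-\deg.$$
Here $\mathcal A$ and $\deg$ include the coefficient. All outer orbits have $\mathscr P<0$.

**(B2)** [BES, §§4.1, 4.5, 4.6] The map $\gamma\mapsto[\gamma,u]\prod q_j^{u\cdot D_j}$ identifies $SC_\Lambda$ with the span of the inner generators of the telescope $T=\bigoplus_\nu CF(H_\nu)[t]$. Under this map, $Q$ is $\kappa$ times the degree of the coefficient. The inclusions $\mathcal F_{\ge p}SC^*(X;\Bbbk)\subset SC^*(X;\Bbbk)$ are quasi-isomorphisms for the undeformed differential $\ell^1$.

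**(B3)** [BES, §§4.2, 4.4, 4.5] The path of Maurer–Cartan elements from $\alpha_0$ to $\beta$ defines an operator $\underline\ell^1_{\alpha_\tau}$ on the span of the generators with $\mathscr P>0$, tensored with $\Bbbk[\tau,d\tau]$ and completed. It does not decrease $\mathcal F$. It equals $\ell^1$ plus the de Rham differential, modulo terms that strictly increase $Q$. On generators with $\mathscr P>3$ it squares to zero, and it specializes at $\tau=1$ to $\ell^1_\beta$.

**(B4)** [BES, §4.6] On those generators, its specialization $\ell^1_{\alpha_0}$ at $\tau=0$ is the telescope differential that counts all rigid Floer and continuation solutions in $M$ for the data in (B1).

### Step 1: regular data on all of $M$

For each $\nu$, make a small generic perturbation of the almost complex structures and continuation data, off the neck and preserving monotonicity. Then $T$ is an ordinary Floer telescope. We claim that the counts with input $x_+$ satisfying $\mathscr P(x_+)>3$ do not change.

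Let the perturbation tend to zero, and consider a Gromov limit of rigid solutions from $x_+$ to $x_-$. Every capped orbit $z$ in the limit has $\mathcal F(z)\ge\mathcal F(x_+)$. Since $\deg x_-\le\deg x_++1$, we get $\mathscr P(x_-)>0$, so $x_-$ is inner.

Suppose an outer orbit occurs, and let $z$ be the one closest to the output. The components between $z$ and $x_-$ are regular by (B1), and bubbles have positive Chern number. So $\deg z\le\deg x_-$. This gives $\mathscr P(z)\ge\mathscr P(x_+)-1>0$, a contradiction.

Hence all cylindrical components are regular, and an index count excludes breaking and bubbling. The claim follows from the implicit function theorem.

### Step 2: the $Q$-filtration is the action filtration of the skeleton

Apply Lemma 2.2 to all the data, with $c=-\nu L\rho_*$. The formulas for $H^\xi$ show that the transported continuation data remain monotone. So the differential of $T$ does not decrease $\mathcal A_\xi$ for any $\xi>0$. It therefore does not decrease the limit $\mathcal A_0$, which equals $Q$ on inner generators. Let $T_{\le a}$ be the quotient of $T$ by the generators with $\mathcal A_0>a$.

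As $\xi\to0$, the Hamiltonians $H^\xi_\nu$ converge uniformly to a continuous function $H^0_\nu$. It equals $\nu L\rho$ on $X_0\cup\mathcal N$ and $\nu L\rho+k_\nu$ elsewhere. These functions vanish on $\mathbb L$ and increase to $+\infty$ off $\mathbb L$. Hence
$$P_a=\varinjlim_\nu HF_{\le a}(H^0_\nu).$$

For fixed $\nu$, the values of $\mathcal A_0$ form a discrete set. Take $a$ outside the countable union of these sets. For small $\xi$, a generator of $CF(H_\nu)$ has $\mathcal A_\xi>a$ exactly when it has $\mathcal A_0>a$. Moreover, the spectrum of $H^\xi_\nu$ stays a fixed distance from $a$. Therefore
$$H\big(CF(H_\nu)/\{\mathcal A_0>a\}\big)=HF_{\le a}(H^\xi_\nu)\cong HF_{\le a}(H^0_\nu).$$

This identification does not depend on the small parameter $\xi$. Indeed, for sufficiently close values of $\xi$, the continuation map between the two regular pairs sends each generator to the corresponding one, by compactness and the implicit function theorem. Using a common $\xi$ for $\nu$ and $\nu+1$ shows that the identification also commutes with continuation in $\nu$. Thus
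$$H^j(T_{\le a})\cong P^j_a.\tag{7.1}$$

### Step 3: comparison with $\ell^1_\beta$

Fix $j$ and take $p\ge j+10$. We form the complexes below after discarding degrees above $p-5$. The remaining generators of $\mathcal F_{\ge p}T$ lie on orbits with $\mathscr P>3$. In particular, they are inner. We claim that
$$\begin{aligned}
H^j\big(SC_\Lambda/Q_{>a},\ \ell^1_\beta\big)
&\cong H^j\big(\mathcal F_{\ge p}SC_\Lambda/Q_{>a},\ \ell^1_\beta\big)\\
&\cong H^j\big(\mathcal F_{\ge p}SC_\Lambda/Q_{>a},\ \ell^1_{\alpha_0}\big)\\
&=H^j(\mathcal F_{\ge p}T_{\le a})\\
&\cong H^j(T_{\le a}).
\end{aligned}$$

The first isomorphism is induced by inclusion. The second is induced by the two evaluation maps from
$$\big((\mathcal F_{\ge p}SC_\Lambda/Q_{>a})\otimes\Bbbk[\tau,d\tau],\ \underline\ell^1_{\alpha_\tau}\big),$$
which is a complex by (B3).

These three maps are quasi-isomorphisms on each $Q$-graded piece, away from the truncation degree. For the inclusion this is (B2). For the evaluations it is the polynomial Poincaré lemma. Each complex is the increasing union, as $a'\to-\infty$, of its subcomplexes $\{a'<Q\le a\}$, and these have finite $Q$-filtrations. So the three maps induce isomorphisms on $H^j$.

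The equality in the third line is (B4) together with Step 1.

For the last isomorphism, $\mathcal F_{\ge p}T_{\le a}$ is the telescope of the subcomplexes $\{\mathcal A\ge\kappa(p-C_*\nu)\}$. Continuation maps do not decrease $\mathcal A$, so every element eventually enters these subcomplexes. The two direct systems therefore have the same direct limit.

All these maps are compatible with changing $a$, with increasing $p$, and with multiplication by homogeneous elements of $\Lambda$. By (7.1), the tower $H^j(SC_\Lambda/Q_{>a},\ell^1_\beta)$ is isomorphic to $P^j$. Its $\varprojlim^1$ vanishes in every degree by (6.4). The Milnor sequence for the completed complex now gives
$$H^j\big(SC^*(X;\Bbbk)\widehat\otimes\Lambda,\ \ell^1_\beta\big)\cong\varprojlim_aP^j_a.$$
By (2.3) and (6.4), the right side is both $SH^j_M(\mathbb L;\Lambda)$ and $\varprojlim_k(QH/I_0^k)^j$. This proves Theorem A. ∎
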